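# Parallel Repetition Fails For Four Entangled Players, And For Three With A Second Round

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the parallel repetition theorem, recently proved for two entangled players, does not extend to entangled multiplayer games. Let $\mathrm{val}^*$ denote the value over finite-dimensional entangled strategies.

**Four players.** There is a one-round 4-player game $\mathcal G$ with $\mathrm{val}^*(\mathcal G)<1$ and $\mathrm{val}^*(\mathcal G^{\otimes n})=\Omega(1/\sqrt n)$.

**No decay at all.** There is a two-round 3-prover protocol $\mathcal G$, with all questions sampled in advance, such that $\mathrm{val}^*(\mathcal G)<1$ and $\mathrm{val}^*(\mathcal G^{\otimes n})\ge 1/40$ for every $n$. The same holds for a one-round 5-player game. Classically, the value of any such protocol tends to $0$.

Both results come from one answer-reduction theorem. It makes entangled players, who send at most four bits each, commit to integers of unbounded size that satisfy a prescribed recursively enumerable relation.

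## 1 Introduction

In a $k$-player game $\mathcal G$, a referee sends correlated questions to $k$ players who cannot communicate, and accepts or rejects their answers. In $\mathcal G^{\otimes n}$ the players face $n$ independent copies at once and must win all of them. The parallel repetition problem asks how fast the value of $\mathcal G^{\otimes n}$ tends to $0$ when $\mathcal G$ cannot be won with certainty.

For two classical players the decay is exponential [Raz98]. For any number of classical players the value tends to $0$ [Ver96]. Exponential decay is known for connected games [DHVY17] and XOR games [BM26]. Girish, Holmgren, Mittal, Raz and Zhan [GHMRZ22] obtained polynomial decay for all 3-player games with binary questions and answers. See [BBK+25, LLM26] for later bounds. With non-signaling strategies, a 3-player game may have no decay at all [HY19].

Entangled strategies lie between these two models. What is known about them is positive:

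1. For two players, Yuen [Yue16] proved polynomial decay, and exponential decay was proved in 2026 [OAI26] (see also [Jai26]).
2. For more players, there are theorems for special question distributions, such as free and anchored games [CWY15, BVY15].

The case of more than two entangled players is raised in [DSV14]. To our knowledge, the literature contains neither a general decay bound nor a counterexample.

### 1.1 Our Results

**Theorem 1.1.** There are a 4-player game $\mathcal G$ and $c>0$ such that $\mathrm{val}^*(\mathcal G)<1$ and $\mathrm{val}^*(\mathcal G^{\otimes n})\ge c/\sqrt n$ for all $n$.

Among one-round games, this leaves only three players as a case where exponential decay might always hold.

**Theorem 1.2.** There is a two-round 3-prover protocol $\mathcal G$ such that $\mathrm{val}^*(\mathcal G)<1$ and $\mathrm{val}^*(\mathcal G^{\otimes n})\ge1/40$ for all $n$. There is also a one-round 5-player game with these properties.

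Verbitsky's theorem applies to classical protocols of this kind, by treating each pair (prover, round) as a player. So it has no entangled analogue.

Our proofs use a recent theorem of Alekseev, Liu and Thom [ALT26], stated below as Theorem 3.1. They also use compactness, so we get no bound on the size of the games. We make no claim about commuting-operator values.

**Techniques.** Long answers that contain the whole question vector are the classical way to slow down parallel repetition [FV02, HHR16, Mit25]. We show that entanglement can simulate such answers inside one fixed game. Answer reduction with entanglement is central to [JNVWY20], but our method is different. It extracts an exact finite module from an approximate representation of a Steinberg group.

The idea that property (T) turns approximate symmetries into exact finite structures is due to Kun and Thom [KT19]; see also [AT26]. Theorem 3.1 was applied to nonlocal games in [GYZ26]. We also use linearity testing [BLR93], constraint gadgets in the style of [Slo19], rounding to traces as in [SV18], and monogamy as in [IKM09].

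## 2 Overview

### 2.1 Organization

Section 4 states the answer-reduction theorem. Sections 5 and 6 derive Theorems 1.1 and 1.2 from it. Section 7 proves it, assuming an extraction theorem that is proved in Section 8.

### 2.2 Labels

Each of $k$ players gets partial information about a random *mode* and commits to an integer *label*. Two *checkers*, who learn the whole mode, prove that the labels satisfy a predicate. A label is encoded as the dimension of a module over a fixed algebra. In the repeated game, the honest label in one coordinate records what the player saw in all coordinates.

### 2.3 Four Players

We give a bipartite graph whose endomorphisms all have nonnegative winding number. This yields a label game with no solution. Its repetition is won whenever one random sum takes its central value.

### 2.4 No Decay

Each coordinate carries a random edge of an expander, in superposition. The players win if the vector of left endpoints lies in a fixed random set $W$ of constant density. In a single copy, coherence tests force the distribution of this vector to be nearly invariant under a lift of the expander. But $W$ breaks every such lift into small components, and these cannot carry a nearly invariant distribution.

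## 3 Preliminaries

Write $\mathbb N=\{1,2,\dots\}$. A PVM is a projective measurement. Strategies are finite-dimensional, and we may take them to be projective with a pure state $\psi$.

In a *two-round protocol*, the referee samples all messages in advance. The first answers are collected before the second messages are sent. Repeated copies run in lockstep.

Given a parameter $\eta$ and two PVMs with the same outcome set, we write $P\approx Q$ if $\sum_\lambda\|(P_\lambda-Q_\lambda)\psi\|^2=O(\eta)$. When $P$ and $Q$ belong to different players, this sum is twice the probability that they disagree.

### 3.1 Previously Known Results

Let $\mathcal M=\prod_{\mathcal U}M_{d_n}(\mathbb C)$ be a tracial ultraproduct, with trace $\tau$ and norm $\|y\|_2=\tau(y^*y)^{1/2}$.

**Theorem 3.1** ([ALT26, Theorem B]). If $\Gamma$ has property (T) and $\pi:\Gamma\to U(\mathcal M)$ is a homomorphism, then $\pi(\Gamma)'\cap\mathcal M=\prod_{\mathcal U}A_n$ for some unital $*$-subalgebras $A_n\subseteq M_{d_n}(\mathbb C)$.

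For a unital ring $R$, the Steinberg group $\mathrm{St}_I(R)$ has generators $x_{ij}(a)$, for distinct $i,j\in I$ and $a\in R$. Its relations are
$$
\begin{aligned}
x_{ij}(a)x_{ij}(b)&=x_{ij}(a+b),\\
[x_{ij}(a),x_{kl}(b)]&=1 &&(j\ne k,\ i\ne l),\\
[x_{ij}(a),x_{jl}(b)]&=x_{il}(ab) &&(i\ne l).
\end{aligned}\tag{1}
$$
For disjoint index sets $J,J'$, let $X_{JJ'}$ be the abelian group generated by the $x_{ij}(a)$ with $i\in J$ and $j\in J'$.

**Theorem 3.2** ([EJ10, Sections 5.4 and 6], [EJK17, Theorem 2.3]). Let $R$ be finitely generated and $3\le |I|<\infty$.

- (a) $\mathrm{St}_I(R)$ has property (T).
- (b) For any partition of $I$ into three nonempty parts $I_1,I_2,I_3$, the union of the six groups $X_{I_pI_q}$ has Kazhdan constant at least an absolute positive constant.
- (c) Let the free product $R\star R$ act on $R^2$ by upper and lower elementary matrices. Then $((R\star R)\ltimes R^2,R^2)$ has relative property (T).

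We also use four standard facts.

- Every recursively enumerable relation on $\mathbb N$ is Diophantine [Mat93].
- $\mathrm{St}_{[m]}(\mathbb F_2)=\mathrm{SL}_m(\mathbb F_2)$ for $m\ge5$ (Steinberg).
- A function $\mathbb F_2^d\to\{\pm1\}$ that fails the linearity test with probability $\epsilon$ is $\epsilon$-close to a character [BCHKS96].
- There is a rational $h>0$ such that for all large $N$, some three permutations of $[N]$ satisfy $\sum_\pi|\pi A\,\triangle\,A|\ge h|A|$ whenever $|A|\le N/2$. (Random permutations do.)

## 4 Games With Integer Labels

**Definition 4.1.** A *scheme* for $k$ players consists of the following.

- A finite set of *modes* $s=(s^1,\dots,s^k)$. The pairs $(j,s^j)$ are the *vertices* of $s$. Each vertex has a designated *home* mode that contains it.
- For each vertex, finite sets of *slots* and *moves*. Each move $V$ acts as an involution $\alpha\mapsto V\alpha$ on the slots of its vertex.
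- A set of *checked* modes, covering every vertex that has a slot. Each checked mode $s$ has a nonempty recursively enumerable set $\mathcal P_s$ of assignments of positive integers to its slots.
- A list of *move tests*, each consisting of a mode and one move at each of its vertices. Every move occurs in a move test of its home mode.

**Definition 4.2.** Let $\Omega$ be a finite set, and let player $j$ have a *view* $\omega\mapsto\omega^j$. *Local data* for a vertex of player $j$ consist of an integer function $\lambda_\alpha(\omega^j)$ for each slot and an involution of the set of views for each move. These involutions must commute, distinct slots must take distinct values at every point, and $\lambda_\alpha\circ V=\lambda_{V\alpha}$.

Data for the vertices of $s$ are *correct on* $\Omega'\subseteq\Omega$ if two things hold:

- if $s$ is checked, the labels lie in $\mathcal P_s$ throughout $\Omega'$;
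- for each move test of $s$, some involution of $\Omega$ preserves $\Omega'$ and induces the listed moves on the views.

**Theorem 4.3.** For every scheme and every $\eta>0$ there is a $(k+2)$-player game with the properties below. Its referee draws a uniform mode $s$, and always tells $s^j$ to player $j$ and $s$ to two extra players, the *checkers*.

For $k=3$ there is also a two-round 3-prover protocol with the same properties. In it, player $j$ learns $s^j$ in round one. Players 1 and 2 learn $s$ in round two, and then act as the checkers.

**Completeness.** For each $B$ there is an auxiliary state such that the following holds. Suppose the players also share
$$\sum_{\omega\in\Omega'}|\omega^1\rangle\cdots|\omega^k\rangle|\omega\rangle|\omega\rangle .$$
(In the protocol, drop the last two factors and assume $\omega^1=\omega^2=\omega$.) Suppose their local data are bounded by $B$, correct on $\Omega'$ for the mode $s$, and known to the checkers. Then they win with certainty.

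Except when acting as a checker, a player uses only its own local data. The measurements commute with every function of $\omega$ that is invariant under the move tests of $s$.

**Soundness.** If the entangled value is $1$, then there exist:

- a state $\psi$;
- for each move a Hermitian unitary $V$, and for each slot a PVM $L_\alpha$, on the owner's space;
- for each checked mode, PVMs $X_s$ and $X'_s$ of the two checkers, with outcomes in $\mathcal P_s$.

They satisfy:

- **(S1)** $L_\alpha\approx X_{s,\alpha}\approx X'_{s,\alpha}$, where $X_{s,\alpha}$ is the $\alpha$-component of $X_s$.
- **(S2)** For each move test there is a tensor product $M$ of Hermitian unitaries, whose factors include the listed moves, with $\|M\psi-\psi\|^2\le\eta$.
- **(S3)** $VL_\alpha V\approx L_{V\alpha}$ when $V$ and $\alpha$ belong to the same vertex.
- **(S4)** $VV'L_\alpha V'V\approx V'VL_\alpha VV'$ when $V,V'$ belong to one vertex and $\alpha$ is any slot of the same player.

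The implied constants depend only on the scheme. By (S2), conjugation by $M$ preserves the relation $\approx$.

The next lemma says that labels known to both checkers behave classically. For a PVM $P$, let $W_P$ be the isometry $\xi\mapsto\sum_\lambda|\lambda\rangle P_\lambda\xi$.

**Lemma 4.4.** Let $P_1,\dots,P_r$ be PVMs of players who do not act as checkers. Suppose $P_t\approx Q_t\approx Q'_t$, where $Q_t$ and $Q_t'$ belong to the first and second checker. Then $W_{P_r}\cdots W_{P_1}\psi$ is within $O_r(\sqrt\eta)$ of $W_{Q_1}\cdots W_{Q_r}\psi$. It changes by $O_r(\sqrt\eta)$ when the $P_t$ are reordered.

*Proof.* Isometries of different players commute. Replacing the innermost $W_{P_t}$ by $W_{Q_t}$ and moving it outward, one at a time, gives the first claim.

To swap two adjacent measurements, first move all earlier ones to a checker in this way. It then suffices to note that, up to $O(\sqrt\eta)$,
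$$W_{P_2}W_{P_1}\psi= W_{Q_1}W_{Q'_2}\psi=W_{Q'_2}W_{Q_1}\psi= W_{P_1}W_{P_2}\psi.\qquad\square$$

## 5 Four Players

Let $k=2$, and let the modes be the pairs $(a,b)\in\mathbb Z_{10}^2$ with $b-a\in\{0,1,3\}$. Write $d(a,b)\in\{0,1,3\}$ for this difference as an integer.

An *endomorphism* is a pair $\phi=(f,g)$ of maps $\mathbb Z_{10}\to\mathbb Z_{10}$ that sends modes to modes. Put
$$d_\phi(a,r)=d(f(a),g(a+r)),\qquad \ell(\phi)=\sum_a\big(d_\phi(a,3)-d_\phi(a,0)\big).$$

**Lemma 5.1.** Every endomorphism has $\ell(\phi)\ge0$, and $\ell(\mathrm{id})=30$.

*Proof.* Define
$$
\begin{aligned}
u_1(a)&=d_\phi(a,1)-d_\phi(a+1,0),\\
u_2(a)&=d_\phi(a,3)-d_\phi(a+2,1),\\
u_3(a)&=d_\phi(a,3)-d_\phi(a+3,0).
\end{aligned}
$$
Then $|u_r(a)|\le3$ and $u_r(a)\equiv f(a+r)-f(a)\pmod{10}$. Since $9<10$, we get the integer identities $u_2(a)=u_1(a)+u_1(a+1)$ and $u_3(a)=u_2(a)+u_1(a+2)$. So $\ell(\phi)=\sum_a u_3(a)=3\sum_a u_1(a)$, which is a multiple of $30$.

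If $\ell(\phi)<0$, then $d_\phi(a,3)=0$ and $d_\phi(a,0)=3$ for every $a$. This means $g(a+3)=f(a)$ and $g(a)=f(a)+3$, and hence $f(a)=f(0)-a$. But then $g(a+1)-f(a)=2$, which is not allowed. The value at the identity is immediate. $\square$

*Proof of Theorem 1.1.* Give each vertex one slot and no moves, and check every mode. Labels encode triples $(n,i,y)$ with $i\in[n]$ and $y\in\mathbb Z_{10}^n$. In mode $s$, the predicate accepts $(n,i,y)$ and $(n',i',z)$ if:

- $(n,i)=(n',i')$ and $(y_i,z_i)=s$;
- every $(y_t,z_t)$ is a mode;
- $\sum_t d(y_t,z_t)=\lfloor4n/3\rfloor$.

No labeling of the vertices satisfies all modes. Indeed, the graph of modes is connected, so all labels would share one pair $(n,i)$. Each coordinate $t$ would define an endomorphism $\phi_t$, with $\phi_i=\mathrm{id}$. The last condition would give $\sum_t\ell(\phi_t)=0$, contradicting Lemma 5.1.

Let $\mathcal G$ be the game of Theorem 4.3 for a small $\eta$, and suppose its value is $1$. Measure all the $L_\alpha$ in sequence. By (S1) and Lemma 4.4, each mode is satisfied with probability $1-O(\sqrt\eta)$. So some labeling satisfies all of them, a contradiction.

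In $\mathcal G^{\otimes n}$, let $(y_t,z_t)$ be the mode of coordinate $t$. In coordinate $i$ the two players use the labels $(n,i,y)$ and $(n,i,z)$, with $\Omega$ a single point and a separate auxiliary state. They win every coordinate when $\sum_td(y_t,z_t)=\lfloor4n/3\rfloor$. By the local central limit theorem this has probability $\Omega(1/\sqrt n)$ for large $n$. Small $n$ follow by monotonicity. $\square$

## 6 No Decay

### 6.1 Instances

An *instance* consists of integers $n$ and $N$, permutations $(\pi_\gamma)_{\gamma\in\mathbb F_2^2}$ of $[N]$, and a set $W_D\subseteq[N]^D$ for each nonempty $D\subseteq[n]$.

A *table* on $D$ is a map $\sigma:\mathbb F_2^2\to(\mathbb F_2^2)^D$. Let $\pi_{\sigma(\gamma)}$ act on $[N]^D$ coordinatewise, and put $\tau_\gamma=\pi_{\sigma(\gamma)}^{-1}\pi_{\sigma(0)}$. The instance is *valid* if:

1. $\pi_0=\mathrm{id}$, and the other three permutations have expansion $h$ as in Section 3.1.
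2. $|W_D|\ge N^{|D|}/40$ for all $D$.
3. For every $D$ and every table on $D$, the graph on $W_D$ with edges $\{x,\tau_\gamma x\}$ has all components of size at most $N/2$.

Validity is decidable.

**Lemma 6.1.** A valid instance exists for every $n$.

*Proof.* Take $N$ large, and put each point in $W_D$ independently with probability $1/20$. Item 2 holds with high probability by a Chernoff bound.

In a graph of maximum degree $6$, at most $(6e)^r$ connected $r$-sets contain a given vertex. So item 3 fails with probability at most $2^n\,256^n\,N^n\,(6e/20)^{N/2}$, which tends to $0$ as $N\to\infty$. $\square$

**Lemma 6.2.** Take a valid instance, $i\in D$, and a table with $\sigma(\gamma)_i=\gamma$ for all $\gamma$. Then every distribution $\nu$ on $[N]^D$ satisfies
$$\sum_{\gamma\ne0}\|\tau_\gamma\nu-\nu\|_1\ \ge\ h\,\nu(W_D)-6\,(1-\nu(W_D)).$$

*Proof.* Let $\nu'$ be the restriction of $\nu$ to $W_D$, and let $\nu_C$ be its restrictions to the components. Then $\|\tau_\gamma\nu'-\nu'\|_1=\sum_C\|\tau_\gamma\nu_C-\nu_C\|_1$.

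Project $\nu_C$ to coordinate $i$. The result is supported on at most $N/2$ points, and $\tau_\gamma$ becomes $\pi_\gamma^{-1}$. Applying expansion to its level sets gives $\sum_\gamma\|\tau_\gamma\nu_C-\nu_C\|_1\ge h\|\nu_C\|_1$. Now sum over $C$, and use $\|\nu-\nu'\|_1=1-\nu(W_D)$. $\square$

### 6.2 The Scheme

Let $k=3$. The modes are
$$s_0=(\mathsf Z,\mathsf Z,\mathsf Z),\qquad s_1=(\mathsf Z,\mathsf X,\mathsf X),\qquad s_2=(\mathsf X,\mathsf Z,\mathsf X).$$
Let $e_1,e_2$ be the standard basis of $\mathbb F_2^2$.

- Each vertex $(j,\mathsf Z)$ has a slot $\alpha_j$. The vertex $(1,\mathsf Z)$ has four more slots $\beta_c$, for $c\in\mathbb F_2^2$.
- Every vertex except $(3,\mathsf Z)$ has two moves $V_1,V_2$. The move $V_l$ fixes the $\alpha$ slots and sends $\beta_c$ to $\beta_{c+e_l}$.
- For $p,l\in\{1,2\}$ there is a move test in mode $s_p$, using $V_l$ at all three vertices.
- The home of $(3,\mathsf Z)$ is $s_0$. The home of $(1,\mathsf X)$ and $(2,\mathsf Z)$ is $s_2$. The other vertices have home $s_1$.

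Only $s_0$ is checked. Its predicate requires the labels of $\alpha_1,\alpha_2,\alpha_3$ to encode
$$(\mathcal I,i,Z_1,(a_t)_{t\in Z_1}),\qquad(\mathcal I,i,Z_2,(b_t)_{t\in Z_2}),\qquad(\mathcal I,i,D,(\gamma_t)_{t\in D}),$$
with the same valid instance $\mathcal I$ and the same $i$. It further requires:

- $i\in D=Z_1\cap Z_2$;
- $b_t=\pi_{\gamma_t}(a_t)$ for all $t\in D$;
- $(a_t)_{t\in D}\in W_D$;
- the label of $\beta_c$ encodes $\gamma_i+c$.

Let $\mathcal G$ be either the protocol or the 5-player game of Theorem 4.3, for a small $\eta$. Theorem 1.2 follows from the next two lemmas.

**Lemma 6.3.** $\mathrm{val}^*(\mathcal G^{\otimes n})\ge1/40$ for all $n$.

*Proof.* Fix a valid instance for $n$. In each coordinate let $\Omega=[N]\times\mathbb F_2^2$, and for $\omega=(a,\gamma)$ write $b=\pi_\gamma(a)$. Players 1 and 2 view all of $\omega$, and player 3 views $\gamma$. The players share the uniform superposition over $\Omega$.

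The move test $(s_1,l)$ adds $e_l$ to $\gamma$ and keeps $a$ fixed. The move test $(s_2,l)$ adds $e_l$ to $\gamma$ and keeps $b$ fixed. These define the moves at all vertices. The definition is consistent at $(3,\mathsf X)$, because both tests induce the same map on the view of player 3.

In each coordinate where it receives $\mathsf Z$, player 1 first measures $a$, player 2 measures $b$, and player 3 measures $\gamma$. The checkers measure the same quantities once they learn the modes. In every mode, these quantities are invariant under the move tests of that mode. So these measurements commute with the later ones, and their timing does not matter.

Let $Z_1,Z_2,D$ be the sets of coordinates where players $1,2,3$ receive $\mathsf Z$. Then $D=Z_1\cap Z_2$. In coordinate $i$, the slots $\alpha_j$ get the constant labels displayed above, and $\beta_c$ gets the function $\gamma+c$ of the view.

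These data are correct in all coordinates if $D=\emptyset$ or $(a_t)_{t\in D}\in W_D$. Given the modes, $(a_t)_{t\in D}$ is uniform. So the players win with probability at least $1/40$. $\square$

**Lemma 6.4.** $\mathrm{val}^*(\mathcal G)<1$.

*Proof.* Suppose not, and take the objects given by soundness. Below, all equalities of outcomes and of laws hold up to an error that tends to $0$ with $\eta$.

Let $V_1,V_2$ be the moves at $(3,\mathsf X)$, and let $L^c$ be the conjugate of $L_{\alpha_3}$ by $V_1^{c_1}V_2^{c_2}$. By (S1) and (S2), Lemma 4.4 applies to the four PVMs $L^c$. By (S4), conjugation by $V_l$ sends $L^c$ to $L^{c+e_l}$, up to $\approx$.

Let the first checker measure $X=X_{s_0}$, and let player 3 measure the $L^c$ in sequence. Call the outcomes $A_1,A_2,A_3$ (for the slots $\alpha_j$), $B_c$ (for the slots $\beta_c$), and $T_c$ (for the $L^c$). By Lemma 4.4, $T_0=A_3$.

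Let $M$ belong to the move test $(s_1,l)$. For each slot $\alpha$ of player 1,
$$MX_\alpha M\approx V_lL_\alpha V_l\approx L_{V_l\alpha}\approx X'_{V_l\alpha}.$$
Conjugating the whole experiment by $M$ leaves its law almost unchanged. The PVMs $X$, $X'$ and $L^c$ belong to three different players, and $X'$ agrees with $X$. With Lemma 4.4 we obtain
$$\big(A_1,(B_c)_c,(T_c)_c\big)\ \overset{\text{law}}=\ \big(A_1,(B_{c+e_l})_c,(T_{c+e_l})_c\big).\tag2$$
In the same way, the test $(s_2,l)$ gives
$$\big(A_2,(T_c)_c\big)\ \overset{\text{law}}=\ \big(A_2,(T_{c+e_l})_c\big).\tag3$$

The predicate relates $T_0$ to the other labels. By (2) and (3), the following relations then hold for every $T_c$:

- it carries the same pair $(\mathcal I,i)$ as $A_1$;
- its $i$-th entry is $B_c=B_0+c$;
- its set $D(T_c)$ is contained in $Z_1\cap Z_2=D(T_0)$.

The law of $(T_c)_c$ is shift invariant, so the four sets $D(T_c)$ are equal.

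Hence the unordered set $\{T_c\}$ defines $\mathcal I$, $i$, $D$, and a table $\sigma$ with $\sigma(\gamma)_i=\gamma$. Denote all this information by $\sigma$, and let $g$ be the $i$-th entry of $T_0$. Shifting the $T_c$ fixes $\sigma$ and shifts $g$. So (2) and (3) say that $g$ is uniform given $(A_1,\sigma)$, and also uniform given $(A_2,\sigma)$.

Let $\nu_\sigma$ and $\nu'_\sigma$ be the conditional laws of $a=(a_t)_{t\in D}$ and $b=(b_t)_{t\in D}$ given $\sigma$. Since $b=\pi_{\sigma(g)}a$, the expectation of $\|\pi_{\sigma(\gamma)}\nu_\sigma-\nu'_\sigma\|_1$ is small for every $\gamma$. So on average $\nu_\sigma$ is nearly invariant under each $\tau_\gamma$, while $\nu_\sigma(W_D)$ is nearly $1$. For small $\eta$ this contradicts Lemma 6.2. $\square$

## 7 Proof of Theorem 4.3

### 7.1 Integers as Dimensions

A *system* is a finitely presented $\mathbb F_2$-algebra $R$ with finitely many *conditions*, each of the form
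$$a=(bv)(\varphi c)\qquad\text{or}\qquad\varphi(av)=1,\qquad a,b,c\in R.$$
A *model* is a finite-dimensional left $R$-module $V$, with $v\in V$ and $\varphi\in V^*$, that satisfies the conditions. The first form means that $aw=\varphi(cw)\,bv$ for all $w\in V$.

Let $F$ have generators $u,\bar u,t,\bar t,p,e,f_1,\dots,f_4$ and relations
$$u\bar u=t\bar t=1,\qquad e^2=e,\qquad tu+u^2t=f_1ef_2,\qquad up+pu+u=f_3ef_4 .$$
Its conditions are $e=v\varphi$ and $\varphi(v)=1$.

**Lemma 7.1.**

- (a) On every nonzero finite-dimensional $F$-module, $e\neq0$.
- (b) Every model of $F$ is a simple module. Its dimension is the rank of the form $(a,b)\mapsto\varphi(abv)$.
- (c) For every $\lambda\in\mathbb N$ there is a model $V_\lambda$ of dimension $\lambda$.

*Proof.* (a) Suppose $e=0$. Then $u$ is conjugate to $u^2$, so it has odd order and is a power of $u^2$. Also $upu^{-1}=p+1$, so $u^2$ commutes with $p$. Hence $u$ commutes with $p$, and $1=0$.

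(b) By (a), a nonzero submodule contains $v$. Then $e=0$ on the quotient, so the quotient is zero. The rank formula follows from simplicity.

(c) Let $u$ be the cyclic shift on the basis $0,\dots,\lambda-1$, and let $p$ project onto the even basis vectors. Then $up+pu+u$ has rank at most one. The permutation $u^2$ is a $\lambda$-cycle, or becomes one after multiplying by a transposition. So some permutation matrix $t$ makes $tu+u^2t$ have rank at most one. Any such matrix equals $fef'$ for suitable $f,f'$, where $e$ is a fixed rank-one idempotent. $\square$

**Lemma 7.2.** For each nonempty recursively enumerable $\mathcal P\subseteq\mathbb N^I$, with $I$ finite, there is a system $T$ with orthogonal idempotents $q_\alpha$ and unital homomorphisms $\iota_\alpha:F\to q_\alpha Tq_\alpha$, for $\alpha\in I$, such that:

- (a) in every model $U$, each $q_\alpha U$ is a model of $F$, and $(\dim q_\alpha U)_\alpha\in\mathcal P$;
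- (b) every $\lambda\in\mathcal P$ comes from a model with $q_\alpha U=V_{\lambda_\alpha}$;
- (c) $q_\alpha T\subseteq\iota_\alpha(F)$.

*Proof.* Write $\mathcal P$ as the projection of the set of positive solutions to finitely many equations in variables $Y\supseteq I$. We may take each equation to be $y=1$, or $y+y'=y''$ with $y,y'$ distinct variables, or $yy'=y''$.

Take orthogonal idempotents that sum to $1$: the $q_\alpha$, one $r_y$ for each $y\in Y$, and one $r_\kappa$ for each product equation $\kappa$. Let $r=1-\sum q_\alpha$. Add the following.

- In each corner $q\in\{q_\alpha,r_y\}$, a copy of $F$, with the conditions $e=(qv)(\varphi q)$ and $\varphi(qv)=1$.
- In each corner $r_\kappa$, two commuting copies $F',F''$ of $F$, with the same conditions imposed on $e'e''$.
- For $\alpha\in I$, an element $l_\alpha\in r_\alpha Tq_\alpha$ that intertwines the two copies of $F$, with $\varphi(l_\alpha v)=1$.

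For idempotents $z,z'\in rTr$, we impose $z\sim z'$ by adding generators $g,g'\in rTr$ with $z=g'g$ and $z'=gg'$. This forces equal ranks, and it can be satisfied whenever the ranks are equal. For the three kinds of equation we impose, respectively:

- $r_y=e$ in the corner $r_y$;
- $r_y+r_{y'}\sim r_{y''}$;
- $e'\sim r_y$, $e''\sim r_{y'}$ and $r_\kappa\sim r_{y''}$.

In a model, $l_\alpha$ is a nonzero map between simple modules, so $\dim q_\alpha U=\dim r_\alpha U$.

In the corner $\kappa$, the space $U_1=e''U$ is a simple $F'$-module, since $e'$ has rank one on it. By Lemma 7.1(a) applied to $F''$ and the quotient, $F''U_1=r_\kappa U$. So $r_\kappa U$ is a direct sum of copies of $U_1$, and the number of copies is $\operatorname{rk}e'$. Hence $\dim r_\kappa U=\operatorname{rk}e'\cdot\operatorname{rk}e''$. This proves (a).

For (b), take a direct sum of models $V_\lambda$, with tensor products in the corners $\kappa$. For (c), note that $q_\alpha g=0$ for every generator $g$ outside the corner $q_\alpha$. $\square$

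### 7.2 A Group for Each System

Arrange indices in four levels, $\{0\}<[m]<C<\{\infty\}$, where $|C|=3$. Let $G_m(R)$ have generators $x_{ij}(a)$, for distinct $i,j$ with $i$ at least as high as $j$, and the relations (1). All generators are involutions.

A model $V$ gives a representation by signed permutations of $V^{[m]\cup C}$. With the convention $\rho_0=v$:

- $x_{ij}(a)$ adds $a\rho_j$ to $\rho_i$, for $i\neq\infty$;
- $x_{\infty j}(a)$ is the sign $(-1)^{\varphi(a\rho_j)}$.

In this representation, the two kinds of condition become
$$x_{12}(a)=\tfrac{1+Z}2+X\tfrac{1-Z}2\quad\text{with }X=x_{10}(b),\ Z=x_{\infty2}(c),\qquad\text{and}\qquad x_{\infty0}(a)=-1.\tag4$$
The *relations of the system* are (1) and (4).

Let $H(R)$ be the group with generators $x_{ij}(a)$, for $i\in[3]$ and $j\in\{0\}\cup[3]$, and relations (1). It acts on $V^3$, and it has property (T) by Lemma 8.1 below.

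**Theorem 7.3 (Extraction).** Fix a system $R$ that has a model, a finite set $A\subseteq R$, and $\delta>0$. For every large enough $m$, there are finitely many relations of the system and an $\epsilon>0$ such that the following holds.

Suppose Hermitian unitary matrices satisfy these relations up to $\epsilon$ in $\|\cdot\|_2$. Then there is a PVM $\{P_{V,\rho}\}$, indexed by models $V$ and points $\rho\in V^3$, such that for all $a\in A$ and all generators $g=x_{ij}(a)$ of $H(R)$,
$$\sum_{V,\rho}\|gP_{V,\rho}g-P_{V,g\rho}\|_2^2\le\delta,\qquad\Big\|x_{\infty1}(a)-\sum_{V,\rho}(-1)^{\varphi(a\rho_1)}P_{V,\rho}\Big\|_2^2\le\delta.\tag5$$

### 7.3 The Game

Fix a finite $A\subseteq F$, containing $1$, such that $\Sigma=\{x_{ij}(a):a\in A\}$ generates $H(F)$. Let $T_s$ be the system of Lemma 7.2 for $\mathcal P_s$. Choose $\delta$ small in terms of $\eta$. Apply Theorem 7.3, with a common $m$, to $(F,A)$ and to each $(T_s,\bigcup_\alpha\iota_\alpha A)$.

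A *party* is either a vertex, or one of the two checkers together with a checked mode. The home of a checker party is its mode. Each party has finitely many $\pm1$ variables, which should satisfy these relations:

- A checker party for $s$ has the chosen relations of $T_s$.
- A vertex has one copy of the chosen relations of $F$ for each slot $\alpha$, in variables $g^\alpha$. Its moves are also variables. They commute with each other and satisfy $Vg^\alpha V=g^{V\alpha}$.

We include the generators that appear in (5) among the variables.

A *constraint* is a set of variables to be measured together, with a list of allowed values. Every singleton is a constraint, and every relation among commuting involutions is a constraint. Each remaining relation has the form $[g,h]=z$, where $z$ commutes with $g$ and $h$. (For a move with $V\alpha\ne\alpha$, introduce a variable $z=g^\alpha g^{V\alpha}$.) We encode such a relation by a magic square with seven new variables:
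$$\begin{matrix}g&g'&gg'\\ h'&h&hh'\\ gh'&hg'&ghh'g'\end{matrix}$$
Each row and each of the first two columns is a constraint with product $1$. The last column has product $z$, and $z$ commutes with all entries. These constraints imply $[g,h]=z$.

Conversely, given $g,h,z$, add a qubit. Let $g'$ flip the qubit, and let $h'$ be $z$ controlled on it. This satisfies all the constraints.

The referee draws a mode $s$, and then a uniform test among the following (including one that always accepts).

1. **Consistency.** Pick a party with home $s$, one of its constraints $\kappa$, and $g\in\kappa$. Its player gets $\kappa$. Every other player gets a *mirror question* naming the party and $g$, and returns a sign. Accept if $\kappa$ is satisfied and the value of $g$ equals the product of the signs.
2. **Link** (if $s$ is checked). Pick a slot $\alpha$ of $s$ and $g\in\Sigma\cup\{x_{\infty1}(1)\}$. Pick two parties, played by different players, among the owner of $\alpha$ and the two checkers. They get the singleton questions for $g^\alpha$ or $\iota_\alpha(g)$, as appropriate. The other players get the name of the test. Accept if the product of all signs is $1$.
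3. **Move.** Pick a move test of $s$. Its vertices get their singleton move questions, and any other players get the name of the test. Accept if the product of all signs is $1$.

A question addressed to a vertex party contains only the vertex and the constraint. In the protocol, such questions and all questions to player 3 are answered in round one. All others are sent and answered in round two. Each player answers once, so a strategy for one copy is again a measurement for each question. The measurement for a vertex question does not depend on the rest of the mode.

### 7.4 Completeness

Each auxiliary register is shared in the state $\sum_x|x\rangle\cdots|x\rangle$ among its holders. The registers are:

- one qubit, held by everyone;
- for each $j$ and $\lambda\le B$, a register $V_\lambda^{[m]\cup C}$, held by player $j$ and the checkers;
- for each checked $s$ and each tuple in $\mathcal P_s$ bounded by $B$, a register $(rU)^{[m]\cup C}$ held by the checkers, where $U$ is the model from Lemma 7.2(b).

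The whole state is thus a uniform superposition of *configurations*. The checkers see the entire configuration, and every other player sees a function of it.

The variable $g^\alpha$ acts as in Section 7.2 on the register indexed by the current value of $\lambda_\alpha$. A checker's variables act on the registers that make up $U^{[m]\cup C}$. Moves act as in the local data, and the magic squares use the qubit. All constraints then hold.

Every variable is a signed permutation of order at most two. It extends to the set of configurations; a move extends by a move test of its home mode. The underlying permutation descends to the part seen by each player, and that player can compute the induced map from its own data. For the checkers' variables, this follows from Lemma 7.2(c).

On a mirror question, each player measures the induced permutation. One checker other than the tested player also includes the signs. The product of all these observables with the tested variable fixes the state, so the test is passed. Link and move tests are passed in the same way, with the remaining players measuring the unsigned induced permutations. All these operators change $\omega$ only through the move tests of $s$, which gives the last assertion of completeness. $\square$

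### 7.5 Soundness

Take strategies whose failure probability is $o(1)$. Identify each variable $g$ with the observable for its singleton question. Let $\hat g$ be the product of the other players' mirror observables, and let $g^\kappa$ be the observable for $g$ within the constraint $\kappa$.

The consistency test gives $g^\kappa\psi=\hat g\psi+o(1)=g\psi+o(1)$. Hence a word in the variables acts on $\psi$ like the reversed word in their mirrors. So every constraint holds on $\psi$ up to $o(1)$.

**Passing to a trace.** Fix a player, and let $Y$ be the square root of its reduced state, with eigenvalues $y_a$. Since $\langle\psi,g\hat g\psi\rangle=1-o(1)$, Cauchy–Schwarz gives $\operatorname{Tr}(gYgY)=1-o(1)$. So $\zeta=\max_g\|[g,Y]\|_{\rm HS}$ is $o(1)$.

Cut the numbers $\log y_a$ into intervals of length $\gamma$, with a random offset, where $\gamma\to0$ and $\zeta/\gamma\to0$. Let $g_0$ be the block-diagonal part of $g$ for the resulting blocks. Then
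$$\mathbb E\|(g-g_0)\psi\|^2=\sum_{a,b}|g_{ab}|^2y_b^2\min\Big\{1,\frac{|\log(y_a/y_b)|}\gamma\Big\}=O\Big(\frac1\gamma\sum_{a,b}|g_{ab}|^2y_b|y_a-y_b|\Big)=O(\zeta/\gamma).$$

Fix a good offset and replace each $g$ by $\operatorname{sign}(g_0)$. This changes $g\psi$ by $o(1)$, so all the estimates above persist.

On positive block-diagonal operators, $\psi$ agrees up to a factor $1+o(1)$ with a convex combination of the normalized block traces. So all the chosen relations hold up to $o(1)$ in this trace. By Markov's inequality, Theorem 7.3 applies to blocks of total weight $1-o(1)$.

We obtain a block-diagonal PVM for each slot and each checker party, satisfying (5) on $\psi$ with error $2\delta$. Let $L_\alpha$ report $\dim V$. Let $X_s$ and $X_s'$ report $(\dim q_\alpha U)_\alpha$, which lies in $\mathcal P_s$ by Lemma 7.2(a).

**Comparing labels.** Consider two parties linked at a slot $\alpha$. Each outcome of their PVMs gives a model of $F$ and a point, after applying $q_\alpha$ in the case of a checker. Let $\nu$ be the joint law of the two outcomes, written $(V,\rho)$ and $(V',\rho')$.

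The group $H(F)$ acts on these pairs diagonally. By the link tests and (5), the vector $\sqrt\nu$ is $O(\sqrt\delta)$-invariant under $\Sigma$. Also $\varphi(\rho_1)=\varphi'(\rho'_1)$ with probability $1-O(\delta)$. By property (T), $\nu$ is $O(\sqrt\delta)$-close to an invariant distribution $\nu^*$. The constant here does not depend on $m$.

The distribution $\nu^*$ is invariant under adding $(av,av')$ to $(\rho_1,\rho'_1)$, for every $a\in F$. So if $\varphi(av)\ne\varphi'(av')$ for some $a$, then $\varphi(\rho_1)\ne\varphi'(\rho_1')$ with conditional probability $1/2$ under $\nu^*$. Hence, with probability $1-O(\sqrt\delta)$, we have $\varphi(av)=\varphi'(av')$ for all $a$. In that case $\dim V=\dim V'$ by Lemma 7.1(b).

Any two of the three parties are either linked or both linked to the third. So (S1) follows.

**Moves.** The move tests give (S2). Conjugating the PVM of slot $\alpha$ by $V$ gives a PVM that satisfies (5) for the slot $V\alpha$, because $Vg^\alpha V=g^{V\alpha}+o(1)$ in the trace norm $\|\cdot\|_2$. The comparison argument applies to this PVM as well, and gives (S3). Finally, (S4) follows from $\|[V,V']\|_2=o(1)$. $\square$

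## 8 Proof of the Extraction Theorem

Let $K\le G_m(R)$ be generated by the $x_{ij}(a)$ with $i\in C\cup\{\infty\}$. For $S\subseteq[m]$, let $P_S$ be generated by the $x_{ij}(a)$ with $i\in[m]\setminus S$.

By (1), the group $P_\emptyset$ normalizes $K$, and $G_m(R)=KP_\emptyset$. The elements $x_{\infty j}(a)$ with $j\in[m]\cup\{0\}$ are central in $K$.

### 8.1 Technical Lemmas

**Lemma 8.1.** The groups $H(R)$, $K$, $G_m(R)$, and $P_S$ for $|S|\le m-3$, have property (T).

*Proof.* Apart from $G_m(R)$, each of these groups is the product of an image of some $\mathrm{St}_I(R)$, with $|I|\geq 3$, and a normal subgroup. The elements of the normal subgroup are products of boundedly many terms $x_{id}(a)$, $x_{\infty i}(a)$ and $x_{\infty d}(a)=[x_{\infty i}(a),x_{id}(1)]$, where $i\in I$ and $d\notin I$.

Apply Theorem 3.2(a), and Theorem 3.2(c) for $R$ and for $R^{\rm op}$. They show that an almost invariant vector is uniformly almost invariant under the whole group. This gives property (T). For $G_m(R)$, use $G_m(R)=KP_\emptyset$. $\square$

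The $x_{ij}(1)$ with $i,j\in[m]$ give a homomorphism from $\mathrm{SL}_m(\mathbb F_2)$ to $P_\emptyset$. Permutation matrices act on the generators by permuting indices. Put $\theta=m^{-1/2}$. From now on, implied constants are absolute.

**Lemma 8.2.** In a unitary representation of $P_\emptyset$, let $E_S$ project onto the $P_S$-invariant vectors. If $|S|,|T|\le3$ and $f=E_Sf$, then $\|E_Tf-E_{S\cap T}f\|=O(\theta)\|f\|$.

*Proof.* Let $U=S\cap T$ and $\|f\|=1$. Choose $\Omega(m)$ permutations that fix $T$ pointwise and send $S\setminus T$ to pairwise disjoint sets. Let $\bar f$ be the average of the corresponding translates of $f$. These permutations lie in $P_T\subseteq P_U$, so $E_T\bar f=E_Tf$ and $E_U\bar f=E_Uf$. It suffices to show that $\|\bar f-E_U\bar f\|=O(\theta)$.

Let $I\subseteq[m]\setminus U$, and let $J\subseteq[m]\cup\{0\}$ be disjoint from $I$. For $i\in I$, the group $X_{\{i\}J}$ fixes all but at most one of the translates. So $\bar f$ is within $O(1/m)$ of its invariant vectors. These groups commute as $i$ varies, so $\bar f$ is within $O(\sqrt m/m)=O(\theta)$ of the $X_{IJ}$-invariant vectors.

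Now take $I=[m]\setminus U$. By Theorem 3.2(b), $\bar f$ is $O(\theta)$-invariant under $\mathrm{St}_I(R)$. Since $P_U=X_{I,\,U\cup\{0\}}\cdot\mathrm{St}_I(R)$, it is $O(\theta)$-invariant under all of $P_U$. $\square$

### 8.2 Reduction to the Irreducible Case

Fix $m$ large in terms of $\delta$, and suppose the theorem fails. Then there is a sequence of assignments whose error on each relation tends to $0$, none of which admits a PVM as in (5). It defines a homomorphism $\pi:G_m(R)\to U(\mathcal M)$ that satisfies (4).

By Theorem 3.1, the commutant of $\pi$ is $\prod_{\mathcal U}B_n$. Split the identity of $B_n$ into minimal projections $p_k$. Each generator commutes in the limit with all sums $\sum\pm p_k$, so it is block diagonal up to $o(1)$. Round its blocks to Hermitian unitaries. Averaged over the blocks with weights $\tau(p_k)$, the error of each relation tends to $0$.

Property (T) gives a finite set of generators and a constant $C'$ such that $\|y-E_By\|_2^2\le C'\sum_g\|[y,\pi(g)]\|_2^2$ for $y\in\mathcal M$. Here $E_B$ is the conditional expectation onto the commutant. In block $k$, with its normalized trace, put
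$$\beta_k=\max_{\|y\|\le1}\Big(\|y-\tau(y)\|_2^2-C'\sum_g\|[y,g]\|_2^2\Big)\ge0 .$$
On a block-diagonal matrix, $E_{B_n}$ takes the normalized trace of each block. Applying the inequality to the direct sum of the maximizers therefore shows that the weighted average of the $\beta_k$ tends to $0$.

If all but a vanishing weight of the blocks admitted PVMs with error $\delta/2$, their direct sum would have error below $\delta$. So there is a sequence of blocks that admit no such PVM, along which $\beta_k$ and the error of each relation tend to $0$. Replace the original sequence by this one. We may thus assume that **the commutant of $\pi$ is $\mathbb C$**. It remains to construct PVMs with error $O(\theta)$.

### 8.3 Linear Functions

By Theorem 3.1, the center $\mathcal Z$ of $\pi(K)'\cap\mathcal M$ is an ultraproduct $\prod_{\mathcal U}\mathcal Z_n$ of abelian algebras. We view it as an algebra of functions on a probability space.

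The group $P_\emptyset$ acts on $\mathcal Z$ by conjugation, written $g\cdot f$. Its invariant functions commute with all of $\pi$, so they are constant. Let $\mathcal A_S$ be the algebra of $P_S$-invariant functions. Informally, it consists of the functions of $(\rho_i)_{i\in S}$.

The action of $\mathrm{SL}_m(\mathbb F_2)$ lets us change coordinates. Consider linear forms over $\mathbb F_2$ in the symbols $\rho_1,\dots,\rho_m$.

- The stabilizer of $\rho_1$ lies in $P_{\{1\}}$. So each $c\in\mathcal A_1$ has a well-defined translate $c[\ell]$ for every nonzero form $\ell$. We abbreviate $c[\rho_1+\rho_2]$ to $c[1{+}2]$, and so on.
- The stabilizer of the span of $(\rho_i)_{i\in S}$ normalizes $P_S$. So each subspace of forms of dimension at most $3$ has its own algebra. Lemma 8.2 applies to any two of these.

A *sign* is a $\pm1$-valued function. Let $\operatorname{dist}$ denote the probability that two signs differ, and write $c\sim c'$ if it is $O(\theta)$. For a sign $c\in\mathcal A_1$, put
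$$\operatorname{def}(c)=\operatorname{dist}(c[1{+}2],\,c[1]c[2]).$$

**Lemma 8.3.** If $\operatorname{def}(c)\le1/100$, then there is a sign $c'\in\mathcal A_1$ with $\operatorname{dist}(c,c')\le2\operatorname{def}(c)$ and $\operatorname{def}(c')\le C_0\theta$, where $C_0$ is absolute.

*Proof.* Let $\epsilon=\operatorname{def}(c)$ and $F_j=c[1{+}j]c[j]$. Put $f=E_1F_2=E_1F_3$ and $c'=\operatorname{sign}f$. Since $\tau(cf)=1-2\epsilon$, we have $\operatorname{dist}(c,c')\le2\epsilon$.

Write $d[\ell,\ell']=c[\ell]c[\ell']c[\ell+\ell']$. Then
$$F_2F_3=d[1{+}2,3]\,d[1{+}3,2]\ \ge\ d[1{+}2,3]+d[1{+}3,2]-1 .$$
Apply $E_1$ and Lemma 8.2. Up to $O(\theta)$ in $L^2$, the left side becomes $f^2$ and the right side becomes $1-4\epsilon$. So $|f|\ge0.9$ outside a set of measure $O(\theta)$.

The three signs
$$c[1{+}3]c[3],\qquad c[1{+}2{+}3]c[1{+}3],\qquad c[1{+}2{+}3]c[3]$$
have product $1$. By Lemma 8.2, their conditional expectations given $\mathcal A_{\{1,2\}}$ are within $O(\theta)$ of $f[1]$, $f[2]$ and $f[1{+}2]$ in $L^2$. So outside an $\mathcal A_{\{1,2\}}$-measurable set of measure $O(\theta)$, they equal $c'[1]$, $c'[2]$ and $c'[1{+}2]$ with conditional probability at least $0.9$ each. There we must have $c'[1]c'[2]c'[1{+}2]=1$. $\square$

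Call a sign $c\in\mathcal A_1$ *linear* if $\operatorname{def}(c)\le C_0\theta$. Lemma 8.2 gives $|\tau(c)-\tau(c)^2|=O(\operatorname{def}(c)+\theta)$. Applying this to a product shows that two linear signs have distance either $O(\theta)$ or $\frac12\pm O(\theta)$. By Lemma 8.3, the classes of nearby linear signs form an $\mathbb F_2$-vector space $\mathcal L$ under multiplication.

### 8.4 The Module

**Lemma 8.4.** For each linear $c$ and each $a\in R$, there is a linear $c^a$ with
$$x_{ij}(a)\cdot c[i]\sim c[i]\,c^a[j]\qquad(i\ne j\in[m]).$$
This makes $\mathcal L$ a right $R$-module. There is also a linear functional $v$ on $\mathcal L$ with $x_{i0}(a)\cdot c[i]\sim(-1)^{v(c^a)}c[i]$.

*Proof.* For $k=1,3$, let $D_k=(x_{k2}(a)\cdot c[k])\,c[k]$, which lies in $\mathcal A_{\{k,2\}}$. The relations (1) and the invariance of $c$ give
$$x_{12}(a)\cdot c[1{+}3]=x_{32}(a)\cdot c[1{+}3].$$
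Substituting $c[1{+}3]\sim c[1]c[3]$ shows that $D_1\sim D_3$. By Lemma 8.2, $\tau(D_1D_3)=\|E_2D_1\|_2^2+O(\theta)$. So $D_1\sim c^a[2]$ for some sign $c^a\in\mathcal A_1$. The other pairs $i,j$ follow by permuting indices.

Now apply to $c$ the identity
$$x_{23}(b)\,x_{12}(a)=x_{12}(a)\,x_{13}(ab)\,x_{23}(b).\tag6$$
For $b=1$ it gives $c^a[2{+}3]\sim c^a[2]c^a[3]$. So by Lemma 8.3 we may take $c^a$ to be linear. For general $b$ it gives $(c^a)^b\sim c^{ab}$. The relations $c^1\sim c$, $(cc')^a\sim c^ac'^a$ and $c^{a+b}\sim c^ac^b$ are immediate.

Repeat the first step with the index $0$ in place of $2$. It shows that $(x_{10}(1)\cdot c)\,c$ is close to a constant sign, which we call $(-1)^{v(c)}$. Finally, (6) with the index $0$ in place of $3$ and $b=1$ gives the formula for general $a$. $\square$

The element $z=\pi(x_{\infty1}(1))$ lies in $\mathcal A_1$, and $\operatorname{def}(z)=0$. By (1),
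$$z^a\sim\pi(x_{\infty1}(a)),\qquad \pi(x_{\infty0}(a))\sim(-1)^{v(z^a)} .$$
Let $\varphi\in\mathcal L$ be the class of $z$. The second relation in (4) gives $v(\varphi^a)=1$ for each condition $\varphi(av)=1$.

For a condition $a=(bv)(\varphi c)$, conjugate a linear sign $\ell$ by the first relation in (4). Since $Z\in\mathcal Z$ commutes with $X$, we find that $\ell^a[2]$ is close to $Z$ when $v(\ell^b)=1$, and close to $1$ otherwise. In the vector space $\mathcal L$ this reads $\ell^a=v(\ell^b)\,\varphi^c$. These are exactly the conditions of the system, stated for the dual module.

### 8.5 Completing the Proof

We now return to finite dimensions. By Lemma 8.1, a fixed power $E'$ of a lazy averaging operator over generators of $P_{\{1\}}$ is within $\theta$ of $E_1$ in operator norm on $L^2$. Each group element acts on $\mathcal Z$ as an ultraproduct of maps on $\mathcal Z_n$: conjugate by a lift, then project onto $\mathcal Z_n$. So $E'$ and $\operatorname{def}$ have versions $E'_n$ and $\operatorname{def}_n$ on $\mathcal Z_n$.

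Let $\mathcal S_n$ be the finite set of signs $c\in\mathcal Z_n$ with
$$\|E'_nc-c\|_2^2\le\theta,\qquad\operatorname{def}_n(c)\le(C_0+1)\theta .$$
Every linear sign is represented by a sequence from the $\mathcal S_n$. Conversely, every such sequence is $O(\theta)$-close to a linear sign: round its image under $E_1$ and apply Lemma 8.3.

Hence any finitely many of the estimates above hold, with slightly larger constants, for all elements of $\mathcal S_n$ and for $\mathcal U$-almost every $n$. Otherwise a sequence of counterexamples would violate them in $\mathcal Z$.

The system is finitely presented. So for almost every $n$, the classes of $\mathcal S_n$ at distance below $1/4$ form a **finite** right $R$-module $\mathcal L_n$, and its dual $V$ is a model. The estimates of Section 8.4 hold in it for all $a\in A$.

For $\ell\in\mathcal L_n$ and $i\le3$, choose a sign $c_{\ell,i}\in\mathcal Z_n$ representing $\ell[i]$. Then $c_{\ell,i}c_{\ell',i}\sim c_{\ell+\ell',i}$ for all $\ell,\ell'$. At each atom of $\mathcal Z_n$, let $\rho_i\in V$ be the character nearest to $\ell\mapsto c_{\ell,i}$. Let $P_{V,\rho}$ be the sum of the atoms with a given triple $\rho$, and put $Z_i(\ell)=(-1)^{\ell(\rho_i)}$.

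The linearity test gives $Z_i(\ell)\sim c_{\ell,i}$ on average over $\ell$. Writing $\ell$ as a random sum of two elements gives the same for every $\ell$. In particular $Z_1(\varphi^a)$ is close to $x_{\infty1}(a)$, which is the second inequality of (5).

Finally, let $Z(\vec\ell)=\prod_{i\le3}Z_i(\ell_i)$, viewed as a function of $\rho$. By Parseval's identity and Lemma 8.4,
$$\sum_\rho\|gP_{V,\rho}g-P_{V,g\rho}\|_2^2=\mathbb E_{\vec\ell}\,\big\|gZ(\vec\ell)g-Z(\vec\ell)\circ g\big\|_2^2=O(\theta).$$
For large $m$ both errors are below $\delta/2$. This contradicts the choice of the sequence in Section 8.2. $\square$
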